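\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mypart}[1]{\par\bigskip\begin{center}\Large\bfseries #1\end{center}\par}
\newcommand{\add}{\mathrm{add}}
\newcommand{\tok}{\mathrm{tok}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Shortest Addition Chains Are NP-Hard under Randomised Reductions\\
and Their Small Steps Are Hard to Approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
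An addition chain builds an integer $N$ from $1$ by repeatedly adding two numbers already built. The least number
$\ell(N)$ of steps is the number of multiplications needed to compute $x^N$, and the number of pair merges needed to
turn $N$ equal letters into one token. The version with many targets was proved NP-complete in 1981, but the complexity
of computing $\ell(N)$ itself has stayed open. We prove that it is NP-hard under randomised reductions with one-sided
error, so a polynomial-time algorithm would give $\NP=\mathrm{ZPP}$. More strongly, the number of small steps,
$\ell(N)-\lfloor\log_2N\rfloor$, has no constant-factor approximation unless $\NP=\mathrm{RP}$. The proof rests on a
lifting theorem: if a quadratic polynomial with positive coefficients has short chains at random powers of two, then,
after a few variables are set to $1$, its monomials are generated by a small monotone network. We also classify
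pair-merge tokenisation, with optimal segmentation, of a single unary string. It is polynomial when the string is
written out, and NP-hard under randomised reductions when its length is given in binary.
\end{abstract}

\section{Introduction}\label{sec:intro}

How many multiplications are needed to compute $x^N$ from $x$? Exponents add, so the answer is the length $\ell(N)$ of
a shortest \emph{addition chain}: a sequence from $1$ to $N$ in which each later term is a sum of two earlier ones. The
question goes back to Dellac~\cite{dellac} and Scholz~\cite{scholz}, and Knuth~\cite[Section~4.6.3]{knuth} surveys it.
At least $\lfloor\log_2N\rfloor$ steps are needed just to reach the magnitude of $N$. All the difficulty lies in the
excess
\[
s(N)=\ell(N)-\lfloor\log_2N\rfloor,
\]
traditionally called the number of \emph{small steps}.

Can $\ell(N)$ be computed in time polynomial in the number of bits of $N$? Downey, Leong and Sethi~\cite{dls} proved
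NP-completeness for chains that must contain a given \emph{set} of numbers. Their theorem is often quoted for a single
number, but it does not cover that case. The same gap appears in tokenisation. Baliga, Xie and Byju~\cite{bxb} proved
that pair-merge tokenisation is strongly NP-complete on datasets of one-letter strings. They left open the case of a
single string under optimal segmentation, and noted that it contains the addition-chain problem. We settle both
questions, using a randomised reduction.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Main results.} Throughout, $N$ is a positive integer with $n$ bits.
\begin{enumerate}
\item \emph{One integer: NP-hard} (Theorem~\ref{thm:main}(i)). Deciding $\ell(N)\le k$ is NP-complete under randomised
  polynomial-time reductions with one-sided error. If $\ell$ is computable in polynomial time, then
  $\NP=\mathrm{ZPP}$.
\item \emph{Small steps: hard to approximate} (Theorem~\ref{thm:main}(ii),(iii)). Unless $\NP=\mathrm{RP}$, no
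  polynomial-time algorithm approximates $s(N)$ within any constant factor, or $\ell(N)$ within an additive error
  $n^c$, for some $c>0$. Unless NP has randomised quasi-polynomial algorithms, the factor $(\log n)^{1-\varepsilon}$ is
  excluded too.
\item \emph{One unary string} (Corollary~\ref{cor:tok}, Theorem~\ref{thm:algo}). Choosing $k$ merges to minimise the
  token count of $\texttt a^N$ under optimal segmentation takes time $N^{O(1)}$. Unless $\NP=\mathrm{RP}$, the count
  cannot be approximated within $n^c$ in time $n^{O(1)}$.
\end{enumerate}
\emph{Further results:} the lifting theorem (Theorem~\ref{thm:lift}), and hardness when doublings are cheaper than
other additions or free (Corollary~\ref{cor:weights}).
\end{minipage}}
\end{center}

\paragraph{Terms from complexity theory.} Our reduction always maps a satisfiable formula to a yes-instance. It maps an
unsatisfiable formula to a no-instance except with exponentially small probability. Either of $\NP=\mathrm{RP}$ and
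$\NP=\mathrm{ZPP}$ would give SAT a randomised polynomial-time algorithm, in the second case one that never errs. We do
not obtain a deterministic reduction; Section~\ref{sec:algo} explains what one would require.

\paragraph{Key idea: chains are networks.} Contract the doublings of a chain. What remains is an acyclic network with
integer lengths on its links, and $N$ is the sum of $2^{\text{length}}$ over all routes through it. Now take a
polynomial $F$ and let $N=F(2^{e_1},\dots,2^{e_m})$. If the routes corresponded to the monomials of $F$, the network
would be a monotone program for $F$, and we could apply monotone lower bounds.

Two things spoil this picture. First, carries let many routes add up to a single bit of $N$. Second, $N$ must have
polynomially many bits, so the exponents $e_i$ are polynomially bounded and satisfy many accidental linear relations.
Plain counting does not help: the chains we must exclude far outnumber the choices of $e$.

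\paragraph{Key idea of the lifting part.} Choose $e$ at random, and suppose that many choices admit a short chain. Many
of these share one network. We restrict to a large set of them on which each of polynomially many linear forms is
either constant or well spread. We then group routes and monomials by their exponents, viewed as linear functions on
this set up to additive constants. If the two sides do not balance group by group, the largest surplus must be about as
large as the largest deficit. Since all terms are positive, a deficit comes from a monomial of $F$. An uncrossing
argument shows that a nearly largest surplus also has a short description. So a well-spread form is confined to a short
interval, which can happen only rarely.

\paragraph{What is new.} The lifting theorem and its consequences for a single integer are new. The monotone gadget of
Section~\ref{sec:warmup} is assembled from known ideas and serves only as a tool. The algorithms of
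Section~\ref{sec:algo} are elementary. Section~\ref{sec:related} gives detailed credit.

\paragraph{Roadmap.} Section~\ref{sec:prelim} relates merges, chains and networks. Part~I proves the hardness, first
with formal variables (Section~\ref{sec:warmup}) and then for integers (Sections~\ref{sec:lift} and~\ref{sec:main}).
Part~II contains the algorithms, and Part~III the discussion. The only outside result used in the hardness proof is
Fact~\ref{fact:col}.

\section{Definitions and two bridges between merges, chains and networks}\label{sec:prelim}

Logarithms are to base $2$, and $[t]=\{1,\dots,t\}$.

\subsection{Chains}

An \emph{addition chain} of length $r$ for $N$ is a sequence $1=a_0,a_1,\dots,a_r=N$ in which each $a_i$ with $i\ge1$ is
given as $a_j+a_{j'}$ with $j,j'<i$. The step is a \emph{doubling} if $j=j'$ and a \emph{proper addition} otherwise.
Let $\ell(N)$ be the least length of a chain for $N$, let $s(N)=\ell(N)-\lfloor\log N\rfloor$, and let $\add(N)$ be the
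least number of proper additions in a chain for $N$.

The binary method gives $\ell(N)\le2n$, so deciding $\ell(N)\le k$ is in NP. Sorting a chain, and deleting repetitions
and terms above $N$, makes it strictly increasing without making it longer. An algorithm \emph{approximates} a quantity
$q$ \emph{within a factor} $\rho$ if it outputs a number in $[q,\rho q]$.

In a strictly increasing chain, call step $i$ \emph{irregular} if $a_i\ne2a_{i-1}$. The next lemma is a weak form of a
bound in~\cite{knuth}.

\begin{lemma}[few irregular steps]\label{lem:irregular}
A strictly increasing chain $a_0,\dots,a_r$ has at most $5(r-\log a_r)$ irregular steps. Hence $\add(N)\le5s(N)$.
\end{lemma}

\begin{proof}
Always $a_i\le2a_{i-1}$. If step $i$ is irregular, then $i\ge2$ and $a_i\le a_{i-1}+a_{i-2}\le3a_{i-2}$. Of the $f$
irregular steps, at least $f/2$ have indices of the same parity, and for these the pairs $\{i-1,i\}$ are disjoint. So
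$a_r\le2^r(3/4)^{f/2}\le2^{r-f/5}$. For the second claim, take a shortest chain for $N$ and write every regular step as
a doubling.
\end{proof}

\subsection{Networks}

A \emph{network} is a directed acyclic graph with a source and a different sink. Its arcs are called \emph{links}, and
parallel links are allowed. A \emph{route} is a path from the source to the sink. We require every node and link to lie
on a route. A \emph{prefix} to a node $z$ is a path from the source to $z$, and a \emph{suffix} from $z$ is a path from
$z$ to the sink. Any prefix $A$ to $z$ and suffix $B$ from $z$ form a route $AB$. A network with $b$ links has at most
$b+1$ nodes and at most $2^b$ routes.

We use networks in two ways.
\begin{itemize}
\item \emph{For integers.} Give each link $\lambda$ an integer \emph{shift} $g_\lambda$, and let $g(\pi)$ be the sum of
  the shifts on a path $\pi$. The network \emph{computes} the number $\sum_\pi2^{g(\pi)}$, summed over all routes.
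\item \emph{For polynomials.} Label each link with a monomial, possibly $1$. The monomial of a route is the product of
  its labels. The network \emph{covers} a polynomial $F$ if, for some labelling, the set of route monomials is exactly
  the set of monomials of $F$. Coefficients and multiplicities are ignored.
\end{itemize}
For a set $Z$ of variables, $F|_Z$ is the polynomial obtained from $F$ by setting each variable in $Z$ to $1$. We write
$F(2^e)$ for $F(2^{e_1},\dots,2^{e_m})$.

\subsection{Two bridges}

Over one letter, a token is determined by its length. Starting from the vocabulary $\{1\}$, a merge adds the sum of two
existing tokens. Let $\tok(N,k)$ be the least number of tokens, repetitions allowed, that sum to $N$, over all
vocabularies built by at most $k$ merges. This is the problem called OPE-seg in~\cite{bxb}, for the single string
$\texttt a^N$. As noted there, the partial merges of Kozma and Voderholzer~\cite{kv} give the same value.

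\begin{lemma}[merges are chains]\label{lem:merges}
$\tok(N,k)=1$ if and only if $\ell(N)\le k$. Moreover $\tok(N,k)\ge\ell(N)-k+1$.
\end{lemma}

\begin{proof}
The vocabularies are exactly the sets of terms of chains of length at most $k$. If $j$ terms sum to $N$, then $j-1$
more steps extend the chain to $N$.
\end{proof}

\begin{lemma}[chains give networks]\label{lem:network}
Every positive integer $N$ is computed by a network with at most $2\,\add(N)+1$ links.
\end{lemma}

\begin{proof}
Take a chain with $\add(N)$ proper additions. Create a source of value $1$ and a node for each proper addition, whose
value is the result of that step. Every term of the chain is $2^j$ times the value of a node created no later, for some
$j\ge0$. For each of the two operands of a proper addition, draw a link of shift $j$ from the corresponding node to the
new node. Join the node corresponding to $N$ to a new sink in the same way. By induction, the value of each node is the
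sum of $2^{g(A)}$ over the prefixes $A$ to it. Finally delete whatever lies on no route.
\end{proof}

\begin{example}[routes that match monomials]\label{ex:match}
Let $F=2^8+(x_1+x_2)(y_1+y_2)$ and $(x_1,x_2,y_1,y_2)=(1,2,1,8)$, so that $N=283$. The chain
\[
1,\ 2,\ \mathbf 3,\ 4,\ 8,\ 16,\ 32,\ \mathbf{35},\ 70,\ 140,\ 280,\ \mathbf{283}
\]
has three proper additions, shown in bold. It gives the following network.
\begin{center}
\begin{tabular}{@{}lccccccc@{}}
\toprule
link & $1\to3$ & $1\to3$ & $1\to35$ & $3\to35$ & $35\to283$ & $3\to283$ & $283\to$ sink\\
\midrule
shift & $0$ & $1$ & $5$ & $0$ & $3$ & $0$ & $0$\\
label & $x_1$ & $x_2$ & $1$ & $y_2$ & $1$ & $y_1$ & $1$\\
\bottomrule
\end{tabular}
\end{center}
The five routes have total shifts $0,1,3,4,8$. With the labels shown, the network covers $F$.
\end{example}

\begin{example}[routes that do not]
The identity $2^8=1+(1+2)(1+2^2)(1+2^4)$ gives a network whose nine routes have total shifts $0,0,1,\dots,7$. None
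matches the one bit of the result. With $j$ factors, $j+1$ proper additions drive a carry through $2^j$ positions. So
spacing the bits of $N$ polynomially far apart does not by itself rule out carries between them.
\end{example}

\subsection{Graph colouring}

Write $\chi(H)$ for the chromatic number of a graph $H$ and $\alpha(H)$ for its independence number.

\begin{fact}[Feige and Kilian~\cite{fk}; Zuckerman~\cite{zuck}]\label{fact:col}
There is a polynomial-time map from SAT formulas $\Phi$ to graphs $H$ with $v\ge|\Phi|$ vertices such that
$\chi(H)\le v^{1/4}$ if $\Phi$ is satisfiable, and $\alpha(H)\le v^{1/4}$ if it is not.
\end{fact}

This is the gap behind the $v^{1-\varepsilon}$ inapproximability of the chromatic number, and it holds with any fixed
positive exponent in place of $1/4$. The reduction of~\cite{fk} is randomised, and~\cite{zuck} derandomises it.

\mypart{Part I.\enspace Hardness}
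\section{Warm-up: the reduction with formal variables}\label{sec:warmup}

Fix a graph $H=(V,E)$ with $v\ge2$ vertices and an integer $1\le\kappa\le v$. We build a bilinear form $F_H$ in $m$
variables. It can be evaluated with $O(m)$ additions if $\chi(H)\le\kappa$. If $\alpha(H)$ is small, covering $1+F_H$
takes many times $m$ links, even after an eighth of the variables are set to $1$.

\subsection{The gadget}

A \emph{rectangle} is a $0/1$ matrix whose support is a nonempty product set $S\times T$. We start from the matrix of
Dietzfelbinger, Hromkovi\v c and Schnitger~\cite{dhs},
\[
G_1=\begin{pmatrix}1&1&0&0\\0&1&1&0\\0&0&1&1\\1&0&0&1\end{pmatrix}
=\begin{pmatrix}1&0&0\\0&1&0\\0&0&1\\1&-1&1\end{pmatrix}
\begin{pmatrix}1&1&0&0\\0&1&1&0\\0&0&1&1\end{pmatrix}.
\]
Let $h$ be the least integer with $(4/3)^h\ge v^2$, put $t=4^h=v^{O(1)}$, and let $G=G_1^{\otimes h}$. Then
\begin{equation}\label{eq:fool}
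G(i,i)=1,\qquad G(i,j)\,G(j,i)=0\quad\text{for }i\ne j,
\end{equation}
because $G_1$ has this property and Kronecker products preserve it. The factorisation writes $G$ as a sum of $3^h$
products of a $\{0,\pm1\}$ column and a $\{0,1\}$ row. Splitting each column into its positive and negative parts gives
\[
G=G^+-G^-,
\]
where each of $G^+$ and $G^-$ is a sum of at most $3^h$ rectangles.

Define a nonnegative integer matrix $M$ with rows and columns indexed by $I=V\times[t]$. Its $t\times t$ block for a
pair $(w,w')$ of vertices is
\[
M_{w,w'}=\begin{cases}G&\text{if }w=w',\\0&\text{if }ww'\in E,\\G^+&\text{otherwise.}\end{cases}
\]

\begin{lemma}[gadget lemma]\label{lem:gadget}
\leavevmode
\begin{enumerate}
\item[(a)] If $\chi(H)\le\kappa$, then $M$ is a sum of at most $2\kappa t$ rectangles.
\item[(b)] If $K\subseteq I$ and $M(\sigma,\tau)>0$ for all $\sigma,\tau\in K$, then $|K|\le\alpha(H)$.
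\end{enumerate}
\end{lemma}

\begin{proof}
(a) For each colour class $U$ and each $i\in[t]$, take the rectangle with row set $U\times\{i\}$ and column set
$U\times\{j:G(i,j)=1\}$. These at most $\kappa t$ rectangles sum to $G$ on each block whose two vertices have the same
colour, and to $0$ elsewhere. Add $G^-$ on each block of two distinct vertices of the same colour. Add $G^+$ on each
block of two non-adjacent vertices of different colours. The result is $M$, and the corrections use at most
$v^23^h\le t$ rectangles.

(b) By \eqref{eq:fool}, distinct elements of $K$ have distinct vertices. These vertices are pairwise non-adjacent, since
the block of an edge is zero.
\end{proof}

Let $p$ be the least prime with $p\ge vt$, so $p\le2vt$. We use the $p^2$ points of $\mathbb F_p^2$ and its $p^2$
non-vertical lines. Each line has $p$ points, each point is on $p$ lines, and two distinct points share at most one
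line. Put $D=\lceil\kappa p/v\rceil$. For $\sigma,\tau\in I$, a point $P$, a line $L$ and $d\in[D]$, introduce variables
$x_{\sigma,P,d}$ and $y_{\tau,L,d}$. Define
\[
F_H=\sum_{\sigma,\tau\in I}\ \sum_{(P,L):\,P\in L}M(\sigma,\tau)
\Bigl(\sum_{d=1}^Dx_{\sigma,P,d}\Bigr)\Bigl(\sum_{d=1}^Dy_{\tau,L,d}\Bigr).
\]
The points and lines make each rectangle of $M$ cost about $p^3$ additions. The $D$ copies raise the number of
variables to the order of the cost in the yes case. Indeed, the number of variables is $m=2vtp^2D$, and
$\kappa p/v\ge1$ gives
\begin{equation}\label{eq:m}
2\kappa tp^3\le m\le4\kappa tp^3 .
\end{equation}
In particular $v^2<m\le v^{O(1)}$.

\subsection{Few additions suffice in the yes case}

Write $F_H=\sum_yyW_y$, where $y$ runs over the $m/2$ $y$-variables and $W_y$ is a linear form in the $x$-variables.

\begin{lemma}\label{lem:upper}
If $\chi(H)\le\kappa$, then all the forms $W_y$ can be computed from the $x$-variables with at most $7m/2$ additions.
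\end{lemma}

\begin{proof}
Take the rectangles of Lemma~\ref{lem:gadget}(a) and compute four rounds of sums.
\begin{enumerate}
\item For each $\sigma$ and $P$, sum $x_{\sigma,P,d}$ over $d$.
\item For each rectangle $S\times T$ and point $P$, sum the results of round 1 over $\sigma\in S$.
\item For each rectangle and line $L$, sum the results of round 2 over $P\in L$.
\item For each $\tau$ and $L$, sum the results of round 3 over the rectangles with $\tau\in T$.
\end{enumerate}
Round 4 yields $W_y$ for every $y=y_{\tau,L,d}$. Round 1 costs at most $m/2$ additions. Since $|I|\le p$, each other
round costs at most $2\kappa tp^3\le m$.
\end{proof}

\subsection{Network size bounds the independence number}

\paragraph{Intuition.} Follow a route with monomial $xy$ from the link carrying $x$ to the link carrying $y$. More and
more $x$-variables can arrive at the current position, and fewer and fewer $y$-variables can still be reached. Two
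points cannot both lie on two lines, so some link on the way sees only one point and one line. Such a link serves only
an independent set of $H$.

\begin{lemma}[monotone lower bound]\label{lem:lower}
Let $Z$ be a set of at most $m/8$ variables. Every network that covers $(1+F_H)|_Z$ has at least
$\dfrac{3vm}{16\,\kappa\,\alpha(H)}$ links.
\end{lemma}

\begin{proof}
Fix a labelling. No route monomial has degree more than $1$ in the $x$-variables, or more than $1$ in the
$y$-variables. Call $x_{\sigma,P,d}$ and $y_{\tau,L,d'}$ \emph{compatible} if $M(\sigma,\tau)>0$ and $P\in L$. An
$x$-variable and a $y$-variable that occur on one route are compatible. For a link $\lambda$, let $X(\lambda)$ and
$Y(\lambda)$ be the sets of $x$-variables and $y$-variables that occur on routes through $\lambda$.

\emph{Live triples.} There are $vtp^3$ triples $(\sigma,P,L)$ with $\sigma\in I$ and $P\in L$. Call a triple \emph{live}
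if some $x=x_{\sigma,P,d}$ and some $y=y_{\sigma,L,d'}$ lie outside $Z$. At most $m/(8D)=vtp^2/4$ groups of $D$ copies
lie wholly in $Z$, and each affects $p$ triples. So at least $\frac34vtp^3$ triples are live.

\emph{Charging a triple to a link.} Fix a live triple and such $x,y$. Since $M(\sigma,\sigma)=1$, some route
$\pi=\lambda_1\lambda_2\cdots$ has monomial $xy$. Say $x$ occurs on $\lambda_i$ and $y$ on $\lambda_j$. We find a link
$\lambda$ of $\pi$ such that
\begin{itemize}
\item[($*$)] all of $X(\lambda)$ has point $P$, all of $Y(\lambda)$ has line $L$, and every pair in
  $X(\lambda)\times Y(\lambda)$ is compatible.
\end{itemize}
Assume $i\le j$. The other case is the same with $x$ and $y$, and points and lines, exchanged.

Let $i\le k\le j$. On a route through $\lambda_k$, no $x$-variable occurs after $\lambda_k$; otherwise its remainder,
appended to $\lambda_1\cdots\lambda_k$, would give a route of degree at least $2$ in the $x$-variables. Likewise no
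$y$-variable occurs before $\lambda_k$. Splicing two routes at $\lambda_k$ therefore shows that every pair in
$X(\lambda_k)\times Y(\lambda_k)$ is compatible.

If $k<j$, the same holds for $X(\lambda_{k+1})\times Y(\lambda_k)$. Indeed, $\lambda_{k+1}$ carries no $x$-variable and
$\lambda_k$ carries no $y$-variable. So each variable of $X(\lambda_{k+1})$ occurs on a prefix to the node between these
links, and each variable of $Y(\lambda_k)$ occurs on a suffix from it.

We have $X(\lambda_i)=\{x\}$ and $Y(\lambda_j)=\{y\}$. Take the largest $k\in[i,j]$ such that all of $X(\lambda_k)$ has
point $P$. If $k=j$, then $\lambda_k$ satisfies ($*$). Otherwise $X(\lambda_{k+1})$ contains $x$ and a variable with a
point $P'\ne P$. The line of each variable in $Y(\lambda_k)$ then contains both $P$ and $P'$. These lines are therefore
all equal, and they equal $L$ because $y\in Y(\lambda_k)$. Again $\lambda_k$ satisfies ($*$). Charge the triple to
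$\lambda_k$.

\emph{Counting.} By ($*$), all triples charged to one link have the same $P$ and $L$, and $M(\sigma,\tau)>0$ for any two
of their first coordinates $\sigma,\tau$. By Lemma~\ref{lem:gadget}(b), a link is charged at most $\alpha(H)$ times. So
there are at least $3vtp^3/(4\alpha(H))$ links, and \eqref{eq:m} finishes the proof.
\end{proof}

\section{From integers back to polynomials}\label{sec:lift}

This section does not use the gadget, and its symbols are local.

\begin{theorem}[lifting theorem]\label{thm:lift}
Let $4\le m\le b$ and $R\ge2$ be integers. Let $F$ be a polynomial of degree at most $2$ in $m$ variables, with
nonnegative integer coefficients and a positive constant term. Suppose that, for at least a $2^{-m}$ fraction of the
vectors $e\in\{0,\dots,R-1\}^m$, the integer $F(2^e)$ is computed by a network with at most $b$ links. Then there is a
set $Z$ of variables with
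\[
|Z|\le\frac{288\,b\log b}{\log R}
\]
such that $F|_Z$ is covered by a network with at most $b$ links.
\end{theorem}

\subsection{Overview}

Write $F=\sum_{u\in\mathcal U}c_ux^u$ with all $c_u>0$. Then $0\in\mathcal U$, each $u\in\mathcal U$ has at most two
nonzero coordinates, and $|\mathcal U|\le\binom{m+2}2\le b^2$. For each vector $e$ as in the hypothesis, fix one network
and one shift vector $g$ with
\begin{equation}\label{eq:value}
\sum_{\text{routes }\pi}2^{g(\pi)}=\sum_{u\in\mathcal U}c_u2^{\ip ue}.
\end{equation}
Both may depend on $e$ in an arbitrary way. The proof has three stages.
\begin{enumerate}
\item \textbf{Restrict.} We pass to a large set $\Omega$ of pairs $(e,g)$ that share a network and on which certain
  linear forms are constant or well spread.
\item \textbf{Match.} We show that on $\Omega$ the exponents on the two sides of \eqref{eq:value} agree up to additive
  constants.
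\item \textbf{Label.} We discard a few variables and turn this matching into labels on the links.
\end{enumerate}

\subsection{Restricting to a well-spread set}

In each network, number the nodes in topological order from $0$ and the links from $1$. To break ties, give link $i$
the \emph{weight} $g_i+2^{-i}$. Distinct paths with the same endpoints then have distinct weights, and if $\pi$ is
heavier than $\pi'$ then $g(\pi)\ge g(\pi')$. Let $A_z$ be the heaviest prefix to $z$ and $B_z$ the heaviest suffix from
$z$. A route is \emph{basic} if it equals $A_z\lambda B_{z'}$ for a link $\lambda$ from $z$ to $z'$. There are at most
$b$ basic routes.

\begin{lemma}[uncrossing]\label{lem:uncross}
If a route $\pi$ is not basic, then there are three strictly heavier routes $\pi_0,\pi_1,\pi_2$ such that
$g(\pi)=g(\pi_1)+g(\pi_2)-g(\pi_0)$ as linear forms in the shifts.
\end{lemma}

\begin{proof}
Let $z'$ be the last node of $\pi$, other than the sink, up to which $\pi$ follows $A_{z'}$. It exists because the
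source qualifies. Let $z$ be the next node, and split $\pi=AB$ at $z$. Since $\pi$ is not basic, $B\ne B_z$. So $z$ is
not the sink, and $A\ne A_z$ by the choice of $z'$. Take $\pi_1=A_zB$, $\pi_2=AB_z$ and $\pi_0=A_zB_z$.
\end{proof}

The \emph{type} of $e$ consists of its numbered network, the set of last links of the paths $A_z$, and the set of first
links of the paths $B_z$. An initial part of a heaviest prefix is a heaviest prefix, and similarly for suffixes. So the
type determines all $A_z$ and $B_z$, and hence the basic routes. There are at most
\[
\Bigl(1+\binom{b+1}2\Bigr)^b\cdot4^b\le b^{3b}
\]
types. Let $\Omega_0$ be the set of pairs $(e,g)$ of a most frequent type. Then
$|\Omega_0|\ge2^{-m}b^{-3b}R^m\ge b^{-4b}R^m$, and distinct points of $\Omega_0$ have distinct $e$. From now on the
network and its basic routes are fixed.

We regard $g(\pi)$ and $\ip ue$ as linear forms in $(e,g)$, and call them \emph{route forms} and \emph{monomial forms}.
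A form is \emph{simple} if it is the form of a basic route, or equals $\ip{u_1+u_2-u_0}e$ with
$u_0,u_1,u_2\in\mathcal U$. Monomial forms are simple. There are at most $b+b^6\le b^7$ simple forms, and all are
integer-valued on $\Omega_0$.

\begin{lemma}[spreading]\label{lem:spread}
There is a set $\Omega\subseteq\Omega_0$ with $|\Omega|\ge b^{-36b}R^m$ and the following property. For any simple forms
$\varphi,\varphi'$, either $\varphi-\varphi'$ is constant on $\Omega$, or it takes each value on fewer than
$b^{-16}|\Omega|$ points of $\Omega$.
\end{lemma}

\begin{proof}
Start with $\Omega_0$. While some difference of simple forms is non-constant on the current set but takes one value on
at least a $b^{-16}$ fraction of it, keep only the points with that value. Each round lowers the dimension of the affine
hull, so there are at most $m+b\le2b$ rounds. Hence $|\Omega|\ge b^{-32b}|\Omega_0|$.
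\end{proof}

\subsection{Every route matches a monomial}

Call two linear forms \emph{equivalent} if their difference is constant on $\Omega$.

\paragraph{Intuition.} There may be exponentially many route forms, while Lemma~\ref{lem:spread} controls only
polynomially many forms. This suffices because we need to look only at the heaviest route that matches no monomial. All
heavier routes do match, so by uncrossing its form is equivalent to a simple one.

\begin{lemma}[matching]\label{lem:match}
Every route form is equivalent to a monomial form, and every monomial form is equivalent to a route form.
\end{lemma}

\begin{proof}
Consider the equivalence classes $C$ that contain a route form or a monomial form. Call $C$ \emph{simple} if it contains
a simple form. Choose a representative $\varphi_C$ of each class, taking a simple form when there is one. At a point
$\omega=(e,g)\in\Omega$, define the \emph{surplus}
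\[
S_C(\omega)=\sum_{\pi:\ g(\pi)\in C}2^{g(\pi)}-\sum_{u\in\mathcal U:\ \ip ue\in C}c_u2^{\ip ue}.
\]
Every exponent here differs from $\varphi_C$ by a constant on $\Omega$. So
\begin{equation}\label{eq:surplus}
S_C(\omega)=\gamma_C\,2^{\varphi_C(\omega)}
\end{equation}
for a real number $\gamma_C$ that does not depend on $\omega$. By \eqref{eq:value}, $\sum_CS_C(\omega)=0$. All terms of
the two sums in $S_C$ are positive, so it suffices to prove that every $\gamma_C$ is zero.

Suppose not. Then there are both \emph{positive} classes, with $\gamma_C>0$, and \emph{negative} classes, with
$\gamma_C<0$. Fix $\omega\in\Omega$, and let $\Sigma>0$ be the total surplus of the positive classes at $\omega$. The
negative classes have total surplus $-\Sigma$.

\emph{Step 1: a large simple deficit.} Each negative class contains a monomial form. So the negative classes are simple
and number at most $b^2$. One of them, $C'$, satisfies
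\[
\Sigma/b^2\le|S_{C'}(\omega)|\le\Sigma .
\]

\emph{Step 2: a large simple surplus.} Call a route \emph{stray} if its class contains no monomial form. The class of a
stray route is positive. So $\Sigma$ is a sum of at most $b^2+2^b\le2^{b+1}$ positive numbers: the surpluses of the
positive classes that contain a monomial form, and the terms $2^{g(\pi)}$ of the stray routes. One of these numbers is
at least $2^{-b-1}\Sigma$.

If it is the surplus of a class containing a monomial form, let $C$ be that class; it is simple. Otherwise let $\pi$ be
the heaviest stray route at $\omega$, and let $C$ be its class. Then $S_C(\omega)\ge2^{g(\pi)}\ge2^{-b-1}\Sigma$. If
$\pi$ is basic, $C$ is simple. If not, the three routes of Lemma~\ref{lem:uncross} are heavier than $\pi$, so they are
not stray. Their forms are equivalent to monomial forms, and hence $g(\pi)$ is equivalent to some
$\ip{u_1+u_2-u_0}e$. In every case $C$ is a simple positive class with
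\[
2^{-b-1}\Sigma\le S_C(\omega)\le\Sigma .
\]

\emph{Step 3: such near-ties are rare.} By Steps 1 and 2 and \eqref{eq:surplus}, for every $\omega\in\Omega$ there are a
simple positive class $C$ and a simple negative class $C'$ with
\[
\Bigl|\,\varphi_C(\omega)-\varphi_{C'}(\omega)+\log\bigl|\gamma_C/\gamma_{C'}\bigr|\,\Bigr|\le b+1 .
\]
There are at most $b^{14}$ pairs $(C,C')$. For a fixed pair, the inequality confines $\varphi_C-\varphi_{C'}$ to a fixed
set of at most $2b+3\le b^2$ integers. This difference of simple forms is not constant on $\Omega$, since $C\ne C'$. By
Lemma~\ref{lem:spread}, the pair serves fewer than $b^{-14}|\Omega|$ points. Summing over the pairs gives
$|\Omega|<|\Omega|$, a contradiction.
\end{proof}

\subsection{Proof of the lifting theorem}

\emph{Step 1: there are few relations.} Let $\mathcal L$ be the space of vectors $c\in\mathbb R^m$ for which $\ip ce$ is
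constant on $\Omega$. The $|\Omega|$ distinct vectors $e$ lie in an affine subspace of dimension $m-\dim\mathcal L$.
Such a subspace projects injectively onto some $m-\dim\mathcal L$ coordinates. Hence
$|\Omega|\le R^{m-\dim\mathcal L}$, and Lemma~\ref{lem:spread} gives
\[
\dim\mathcal L\le\frac{36\,b\log b}{\log R}.
\]

\emph{Step 2: the set $Z$.} Start with $Z=\emptyset$. While some vector in $\mathcal L$ has at most $8$ nonzero
coordinates, not all in $Z$, add its support to $Z$. Each chosen vector is nonzero at a coordinate where all earlier
ones vanish, so the chosen vectors are linearly independent. At the end
$|Z|\le8\dim\mathcal L\le288\,b\log b/\log R$, and
\begin{equation}\label{eq:closed}
\text{every vector in $\mathcal L$ with at most $8$ nonzero coordinates vanishes outside $Z$.}
\end{equation}

\emph{Step 3: monomials on routes.} For a route $\pi$, choose $u\in\mathcal U$ with $g(\pi)$ equivalent to $\ip ue$, as
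Lemma~\ref{lem:match} allows. Let $\mu(\pi)$ be $u$ with the coordinates in $Z$ deleted. Two choices of $u$ differ by a
vector in $\mathcal L$, so by \eqref{eq:closed} they give the same $\mu(\pi)$. By the second half of
Lemma~\ref{lem:match}, the values of $\mu$ are exactly the exponent vectors of the monomials of $F|_Z$. In particular
$0$ is a value.

Let $A,A'$ be prefixes to a node and $B,B'$ suffixes from it. The form $g(AB)+g(A'B')-g(AB')-g(A'B)$ is identically
zero. So the same signed sum of the four chosen vectors $u$ lies in $\mathcal L$. It has at most $8$ nonzero
coordinates, and \eqref{eq:closed} gives
\begin{equation}\label{eq:exchange}
\mu(AB)-\mu(A'B)=\mu(AB')-\mu(A'B').
\end{equation}

\emph{Step 4: monomials on links.} Below, minima of vectors are taken coordinatewise. For a prefix $A$ to a node $z$, put
\[
\psi(A)=\mu(AB)-\min_{A'\text{ to }z}\mu(A'B),
\]
where $B$ is a suffix from $z$. By \eqref{eq:exchange}, the choice of $B$ does not matter. The empty prefix has
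$\psi=0$. A whole route has $\psi(\pi)=\mu(\pi)$, because $\mu$ is nonnegative and takes the value $0$.

For a link $\lambda$ from $z$ to $z'$ and a suffix $B$ from $z'$,
\[
\psi(A\lambda)-\psi(A)=\min_{A'\text{ to }z}\mu(A'\lambda B)-\min_{A''\text{ to }z'}\mu(A''B).
\]
The right side does not depend on $A$. It is a nonnegative integer vector, because each $A'\lambda$ is one of the
prefixes $A''$. Label $\lambda$ with the monomial that has this exponent vector. Along a route $\pi$ the exponents
telescope to $\mu(\pi)$. So the network covers $F|_Z$, which proves Theorem~\ref{thm:lift}. \qed

\section{A single integer}\label{sec:main}

\begin{theorem}[main theorem]\label{thm:main}
Let $N$ be given in binary, with $n$ bits.
\begin{enumerate}
\item[(i)] There is a randomised polynomial-time map from SAT formulas $\Phi$ to pairs $(N,k)$ such that $\ell(N)\le k$
  always holds if $\Phi$ is satisfiable, and $\ell(N)>k$ holds with probability at least $1-2^{-|\Phi|}$ if it is not.
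  Hence a polynomial-time algorithm for $\ell$ implies $\NP=\mathrm{ZPP}$, and a bounded-error randomised one implies
  $\NP=\mathrm{RP}$.
\item[(ii)] There is a constant $c>0$ such that, unless $\NP=\mathrm{RP}$, no randomised polynomial-time algorithm
  approximates $s(N)$ or $\add(N)$ within a constant factor, or $\ell(N)$ within an additive error $n^c$.
\item[(iii)] Let $\varepsilon>0$. Unless every problem in NP has a bounded-error quasi-polynomial-time algorithm, no
  randomised polynomial-time algorithm approximates $s(N)$ or $\add(N)$ within a factor $(\log n)^{1-\varepsilon}$.
\end{enumerate}
\end{theorem}

\subsection{The construction}

Take $H$, $\kappa$, $F_H$ and $m$ as in Section~\ref{sec:warmup}, and an integer $1\le\rho\le v$. Put $b=41\rho m$, and
let $R$ be the least power of two with $R\ge b^{10^5\rho}$. Choose $e\in\{0,\dots,R-1\}^m$ uniformly at random and output
\[
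N=2^{2R}+F_H(2^e),\qquad k=2R+4m .
\]
The entries of $M$ are at most $m$, so $2^{2R}\le N\le m^32^{2R}$ and $n\le3R$. Since $b=v^{O(1)}$, the construction
takes time $v^{O(\rho)}$.

\begin{proposition}[yes case]\label{prop:yes}
If $\chi(H)\le\kappa$, then for every $e$ there is a chain for $N$ made of $2R$ doublings and at most $4m$ further steps.
Hence $\ell(N)\le k$, $s(N)\le4m$ and $\add(N)\le4m$.
\end{proposition}

\begin{proof}
Double $R$ times, starting from $1$. This produces the value $2^{e_x}$ of every $x$-variable. Compute the values of all
$W_y$ in at most $7m/2$ steps, by Lemma~\ref{lem:upper}. Now start a running total at $2^R$ and double it $R$ times. For
each $y$-variable, add $W_y$ to the total when exactly $e_y$ doublings remain. These additions take $m/2$ steps, and the
final total is $2^{2R}+\sum_y2^{e_y}W_y=N$. The bound on $s(N)$ follows from $\lfloor\log N\rfloor\ge2R$.
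\end{proof}

Example~\ref{ex:match} follows this pattern with $R=4$.

\begin{proposition}[no case]\label{prop:no}
If $\alpha(H)\le v/(250\rho\kappa)$, then with probability more than $1-2^{-m}$,
\[
\add(N)>20\rho m,\qquad s(N)>4\rho m,\qquad \ell(N)>2R+4\rho m .
\]
\end{proposition}

\begin{proof}
Suppose that $\add(N)\le20\rho m$ for at least a $2^{-m}$ fraction of the vectors $e$. For these, Lemma~\ref{lem:network}
gives a network with at most $40\rho m+1\le b$ links. Apply Theorem~\ref{thm:lift} to $F=2^{2R}+F_H$. It yields a set $Z$
with
\[
|Z|\le\frac{288\cdot41\rho m}{10^5\rho}<\frac m8
\]
and a network with at most $b$ links that covers $F|_Z$. This polynomial has the same monomials as $(1+F_H)|_Z$. By
Lemma~\ref{lem:lower}, the network has at least $\frac3{16}\cdot250\rho m>41\rho m=b$ links, a contradiction.

This proves the first inequality. The second follows from Lemma~\ref{lem:irregular}, and the third from
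$\lfloor\log N\rfloor\ge2R$.
\end{proof}

\subsection{Proof of the main theorem}

Map $\Phi$ to $H$ by Fact~\ref{fact:col} and put $\kappa=\lfloor v^{1/4}\rfloor$. If $\Phi$ is satisfiable,
Proposition~\ref{prop:yes} applies. If it is not, Proposition~\ref{prop:no} applies whenever $\rho\le\sqrt v/250$. Each
choice of $\rho$ below meets this condition for all long enough formulas; the finitely many others are decided
directly. The error probability is below $2^{-m}\le2^{-|\Phi|}$.

\emph{Part (i).} Take $\rho=1$. The construction runs in polynomial time and has the stated properties. A
polynomial-time algorithm for $\ell$ would give $\NP\subseteq\mathrm{coRP}$. Then $\NP=\mathrm{coNP}\subseteq\mathrm{RP}$,
so $\NP=\mathrm{ZPP}$. A bounded-error algorithm would give $\NP\subseteq\mathrm{BPP}$, which implies $\NP=\mathrm{RP}$ by
the self-reducibility of SAT.

\emph{Part (ii).} Let $\rho$ be any fixed positive integer. A $\rho$-approximation of $s(N)$ or $\add(N)$ is at most
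$4\rho m$ in the yes case and more than $4\rho m$ in the no case. So it puts SAT in BPP. For the additive statement take
$\rho=2$. The values of $\ell(N)$ in the two cases are more than $4m$ apart. Also $n\le3R=m^{O(1)}$, so $n^c\le m$ for a
suitable constant $c>0$.

\emph{Part (iii).} We may assume $\varepsilon<1$. Choose a positive integer $j$ with $(j+1)(1-\varepsilon)<j$, and take
$\rho=\lceil(\log v)^j\rceil$. Then $\log n=O((\log v)^{j+1})$. So $n$ and the running time are quasi-polynomial in
$|\Phi|$, and $(\log n)^{1-\varepsilon}\le\rho$ for large $v$. Conclude as in part (ii). \qed

\subsection{Tokenisation and cheaper doublings}

\begin{corollary}[one unary string]\label{cor:tok}
With $N$ in binary, deciding $\tok(N,k)=1$ is NP-complete under randomised reductions with one-sided error. Unless
$\NP=\mathrm{RP}$, no algorithm running in time $n^{O(1)}$ approximates $\tok(N,k)$ within a factor $n^c$.
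\end{corollary}

\begin{proof}
Take $\rho=2$. By Lemma~\ref{lem:merges}, $\tok(N,k)=1$ in the yes case and $\tok(N,k)>4m>n^c$ in the no case. The same
lemma gives membership in NP.
\end{proof}

In exponentiation, a squaring is often cheaper than a general multiplication. In shift-and-add multiplication by a
constant, doublings are free.

\begin{corollary}[weighted chains]\label{cor:weights}
Fix a rational $\theta\in[0,1]$. Charge $\theta$ for each doubling and $1$ for each proper addition. Computing the least
cost of a chain for $N$ is NP-hard under randomised reductions with one-sided error.
\end{corollary}

\begin{proof}
Take $\rho=1$. In the yes case some chain costs at most $2\theta R+4m$. A chain of length $r$ with $f$ proper additions
costs $\theta r+(1-\theta)f$. In the no case $r>2R+4m$ and $f>4m$, so every chain costs more than $2\theta R+4m$.
\end{proof}

\begin{remark}[one choice of exponents for all graphs]\label{rem:advice}
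The variables and the number $R$ depend only on $v$, $\kappa$ and $\rho$. There are at most $2^{v^2}<2^m$ graphs on $v$
vertices. By a union bound, a single vector $e$ works in Proposition~\ref{prop:no} for all graphs that satisfy its
hypothesis. So the reduction can be made deterministic given polynomial advice.
\end{remark}

\mypart{Part II.\enspace Algorithms and the limits of hardness proofs}
\section{Exact algorithms and the role of randomness}\label{sec:algo}

Corollary~\ref{cor:tok} needs the binary encoding: when $\texttt a^N$ is written out, the problem is easy. The reason is
that good chains consist mostly of doublings. We use Brauer's bound $s(N)=O(n/\log n)$~\cite{brauer}.

\begin{theorem}\label{thm:algo}
Let $N\ge2$.
\begin{enumerate}
\item[(i)] For $j\ge0$, whether $s(N)\le j$ can be decided in time $n^{O(j+1)}$.
\item[(ii)] $\tok(N,k)$ can be computed in time $N^{O(1)}$, plus the time to read $k$.
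\end{enumerate}
\end{theorem}

\begin{proof}
A strictly increasing chain is determined by its length and by the position and the two operands of each irregular step.
So the chains of length at most $2n$ with at most $f$ irregular steps can be listed in time $n^{O(f+1)}$. With
Lemma~\ref{lem:irregular}, this proves (i).

For (ii), first compute $\ell(N)$ by trying $j=0,1,\dots$ in (i). By Brauer's bound this takes time
$2^{O(n)}=N^{O(1)}$. If $k\ge\ell(N)$, the answer is $1$. Otherwise let $J=\min(k,n-1)$, so that $k-J\le s(N)$. The
vocabulary $\{1,2,4,\dots,2^J\}$ shows that
\[
\tok(N,k)\le N/2^J+J\le nN/2^J .
\]
Hence an optimal vocabulary has a token of length at least $2^J/n$. In sorted order it is a strictly increasing chain of
length at most $k$. By Lemma~\ref{lem:irregular}, it has at most $5(k-J+\log n)=O(n/\log n)$ irregular steps. List all
$N^{O(1)}$ such chains, and evaluate each by dynamic programming over the lengths $0,\dots,N$.
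\end{proof}

Part (i) also says what a deterministic reduction would have to achieve.

\begin{corollary}\label{cor:det}
Let $\Phi\mapsto(N,k)$ be a deterministic polynomial-time many-one reduction from SAT to the question $\ell(N)\le k$.
Unless SAT is decidable in quasi-polynomial time, for every $j$ there are infinitely many unsatisfiable $\Phi$ with
$s(N)>(\log|\Phi|)^j$.
\end{corollary}

\begin{proof}
Suppose this fails for some $j$. By Theorem~\ref{thm:algo}(i), in quasi-polynomial time we can either compute $\ell(N)$,
which decides $\Phi$, or learn that $s(N)>(\log|\Phi|)^j$. In the second case $\Phi$ is satisfiable, with finitely many
exceptions.
\end{proof}

So such a reduction must construct, without random bits, integers whose number of small steps exceeds every power of
$\log n$. The strongest general bound we know is Sch\"onhage's inequality
$\ell(N)\ge\log N+\log\nu(N)-2.13$, where $\nu(N)$ is the number of $1$-bits~\cite{schonhage}. It never certifies more
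than $\log n$ small steps. This indicates a difficulty; it is not an impossibility proof.

\mypart{Part III.\enspace Discussion}
\section{Related work and connections}\label{sec:related}

\begin{itemize}
\item \emph{Addition chains.} Erd\H os~\cite{erdos} showed by counting that Brauer's bound is asymptotically tight for
  almost all $N$; see~\cite{ddv} for recent work on the distribution of $\ell$. The enumeration in
  Theorem~\ref{thm:algo} is of the same kind, and part (i) may be folklore. Hansen~\cite{hansen} studied sparse integers
  with a large leading power of two. The chain of Proposition~\ref{prop:yes} extends his chain for numbers of the form
  $2^A+xy$. His lower bound for such sparse integers, as presented in~\cite{knuth}, concerns star chains, in which each
  step uses the previous term, and needs exponentially large gaps between the bits.
\item \emph{Hardness with many targets.} The closest earlier result is that of Downey, Leong and Sethi~\cite{dls}. Fiege,
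  Cantaloube, Lange and Solnon~\cite{fcls} recently proved NP-completeness of multiplication by several constants with
  shifts, additions and subtractions. They do not treat a single constant.
\item \emph{Unary tokenisation.} Kastreva, Whittington, Komm and Pimentel~\cite{kwkp} derived weak NP-hardness for unary
  datasets from~\cite{dls}. Strong NP-completeness for datasets is due to Baliga, Xie and Byju~\cite{bxb} and to Ion,
  Mateiu, Miclaus and Popa~\cite{immp}. For one unary string and merges that must replace every occurrence,
  \cite{bxb} gives a closed formula. By Corollary~\ref{cor:tok}, allowing merges to skip occurrences turns that easy
  problem into a hard one when the length is in binary. Lemma~\ref{lem:merges} is the one-letter case of the
  correspondence between merges and grammars in~\cite{bxb}.
\item \emph{Sources of the gadget.} Reducing colouring to rectangle covers by blowing up vertices goes back to
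  Simon~\cite{simon}. The low-rank matrix with property \eqref{eq:fool} is from~\cite{dhs}. The charging argument of
  Lemma~\ref{lem:lower} follows Mehlhorn~\cite{mehlhorn} and Pippenger~\cite{pippenger}. Its use for Kronecker products,
  and the matching evaluation scheme of Lemma~\ref{lem:upper}, follow Find et al.~\cite{find}. We adapt these ideas to
  networks in which some variables have been set to $1$.
\item \emph{Relatives of the lifting argument.} Lemma~\ref{lem:spread} is a version, for linear forms, of the
  density-restoring step in communication complexity~\cite{glmwz}. Describing a route by its departures from a tree of
  best paths is standard for $k$ shortest paths~\cite{eppstein}. The central new step is Lemma~\ref{lem:match}, which
  combines the two with positivity to handle all carries at once.
\end{itemize}

\paragraph{Connections to circuit minimisation.} Computing $\ell(N)$ is circuit minimisation for circuits of addition
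gates with one output. For Boolean circuits, the NP-hardness of minimising multi-output functions~\cite{ilo} and partial
functions~\cite{hirahara} was also proved by randomised reductions, with random bits supplying hard objects that we
cannot construct explicitly. Here the random exponents have the same distribution in the yes and no cases. Their role is
to make any short chain behave like a monotone computation, and the gap then comes from a monotone lower bound.

\section{Scope, limitations and open problems}\label{sec:limits}

\paragraph{How large are the hard instances?} The reduction is polynomial but of enormous degree, and we have not tried
to optimise it. The integers it produces are very sparse, and the constant $c$ is tiny. The results are asymptotic and
worst-case. They do not bound the effort needed for a particular exponent of cryptographic size. Nor do they exclude
good multiplicative approximations of $\ell(N)$ itself: Brauer's method already has ratio $1+O(1/\log n)$.

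\paragraph{What is not covered.} We do not show that a polynomial-time algorithm for $\ell$ implies $\mathrm P=\NP$; the
consequence we obtain is $\NP=\mathrm{ZPP}$. Chains with subtraction are not covered either. Lemma~\ref{lem:match} needs
all routes to contribute positively, and subtraction would let a chain exploit the low rank of $G$.

\subsection{Open problems}

\paragraph{A deterministic reduction.} Can the exponent vector of Remark~\ref{rem:advice} be constructed in polynomial
time? That would give NP-completeness in the usual sense. Corollary~\ref{cor:det} suggests a first goal: explicit
$n$-bit integers with more than polylogarithmically many small steps.

\paragraph{Subtraction.} Is it NP-hard to find a shortest addition--subtraction chain, or a smallest
shift--add--subtract circuit for one constant?

\paragraph{The true ratio.} Is $s(N)$ hard to approximate within $n^\varepsilon$ for some $\varepsilon>0$? Our gap $\rho$
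is of order $\log R/\log b$, so this construction stays below $\log n$. Is Brauer's additive error $O(n/\log n)$ the best
possible in polynomial time?

\end{document}
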